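# A singular Frobenius theorem without decomposability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a germ of integrable holomorphic $q$-form whose zero set has codimension at least $q+2$ equals $u\,df_1\wedge\dots\wedge df_q$ with $u$ a unit. Unlike Malgrange's theorem, this does not assume that the form is a product of 1-forms. The bound $q+2$ is optimal. It follows that every component of the singular set of a foliation of dimension $k$ and codimension $q$ has dimension at least $\min(k,q)-1$, which is optimal for all $k$ and $q$. We also extend the stability theorem of Cerveau and Lins Neto to every codimension and any number of parameters. For foliations, its decomposability hypothesis becomes automatic when the singular set has codimension at least $q+2$.

## 1. Introduction

Fix $1\le q\le n-1$ and put $k=n-q$. Let $\eta\not\equiv0$ be a holomorphic $q$-form on a domain in $\mathbb C^n$, with zero set $Z(\eta)$.

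We call $\eta$ *decomposable at $x$* if near $x$ it is a product $\omega_1\wedge\dots\wedge\omega_q$ of holomorphic 1-forms. We call it *integrable* if it is decomposable at every point outside $Z(\eta)$, with $d\omega_i\wedge\eta=0$ for all $i$. A singular foliation of codimension $q$ on a complex manifold is locally given by an integrable $q$-form whose zero set is the singular set of the foliation.

A *defining map* for $\eta$ on an open set $V$ is a holomorphic map $f\colon V\to\mathbb C^q$ such that
$$\eta=u\,df_1\wedge\dots\wedge df_q,\qquad u\in\mathcal O^*(V).$$
By Frobenius' theorem, an integrable form has a defining map near every point outside $Z(\eta)$.

### Previously known results

**Malgrange's theorem** [M1, M2]. *Let $\eta=\omega_1\wedge\dots\wedge\omega_q$ be an integrable germ with $\operatorname{codim}Z(\eta)\ge3$. Then the module generated by the $\omega_i$ has a basis $df_1,\dots,df_q$. In particular, $\eta$ has a defining map.*

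Cerveau and Lins Neto observed that decomposability cannot simply be dropped here [CLN, Example 3]. They proved two theorems in codimension two.

* *Stability* [CLN, Theorem 1 and Corollary 1]. Let $\eta_0$ be a decomposable germ of 2-form with $\operatorname{codim}Z(\eta_0)\ge3$. Every one-parameter deformation $\eta_s$ with $\eta_s\wedge\eta_s=0$ is decomposable. If the $\eta_s$ are integrable, they have a holomorphic family of defining maps.
* *Singular set* [CLN, Theorem 2]. A homogeneous integrable 2-form on $\mathbb C^4$ cannot have an isolated zero.

They asked whether a non-homogeneous germ on $\mathbb C^4$ can have an isolated zero [CLN, Problem 1]. Corrêa and Suwa [CS] answered this negatively using Baum–Bott residues: *if $k\le q$, a nonempty singular set has dimension at least $k-1$* (see also [CCJS, §4]). This is the best local bound known to me. It does not cover $k>q$, where singular sets of dimension less than $k-1$ do occur.

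### Results

Our main theorem describes all singularities of dimension less than $k-1$, for every $k$ and $q$.

**Theorem 1.** *Let $\eta$ be a germ at $0\in\mathbb C^n$ of integrable $q$-form with $\operatorname{codim}Z(\eta)\ge q+2$. Then*
$$\eta=u\,df_1\wedge\dots\wedge df_q$$
*for some holomorphic germs $u,f_1,\dots,f_q$ with $u(0)\neq0$.*

This is the case $S=Z(\eta)$ of the following extension theorem.

**Theorem 2.** *Let $\eta$ be an integrable $q$-form near $0\in\mathbb C^n$ with $\operatorname{codim}Z(\eta)\ge q+1$. Suppose that $\eta$ has a defining map near every point outside an analytic set $S$ of codimension at least $q+2$. Then $\eta$ has a defining map near $0$.*

In neither theorem can $q+2$ be replaced by $q+1$ (Section 6).

**Corollary 3.** *Every irreducible component of the singular set of a foliation of dimension $k$ and codimension $q$ on a complex manifold has dimension at least $\min(k,q)-1$. This bound is attained for all $k,q\geq 1$.*

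In particular, isolated singular points occur only in dimension one or in codimension one.

**Corollary 4.** *Let $q\ge2$ and let $\eta$ be an integrable $q$-form with $\operatorname{codim}Z(\eta)\ge q+1$. The points at which $\eta$ has no defining map are exactly those at which it is not decomposable. They form a union, possibly empty, of irreducible components of $Z(\eta)$ of codimension $q+1$.*

So for 2-forms, the decomposability hypothesis in Malgrange's theorem needs to be checked only at one point of each codimension-three component of $Z(\eta)$.

**Theorem 5.** *Let $\eta_s$, $s\in(\mathbb C^r,0)$, be a holomorphic family of $q$-forms on $(\mathbb C^n,0)$ such that every value $\eta_s(x)$ is a decomposable covector.*

1. *If $\eta_0=\alpha_1\wedge\dots\wedge\alpha_q$ and $\operatorname{codim}Z(\eta_0)\ge3$, then $\eta_s=\beta_{1,s}\wedge\dots\wedge\beta_{q,s}$ for holomorphic families of 1-forms with $\beta_{i,0}=\alpha_i$.*
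2. *If in addition all $\eta_s$ are integrable, then $\eta_s=u_s\,df_{1,s}\wedge\dots\wedge df_{q,s}$, where $u$ and the $f_i$ are holomorphic in $(x,s)$ and $u$ is a unit.*
3. *If all $\eta_s$ are integrable and $\operatorname{codim}Z(\eta_0)\ge q+2$, the conclusion of (2) holds without assuming $\eta_0$ decomposable.*

### What is new

For $q=1$, Theorem 1 is Malgrange's theorem [M1]. For $k\le q$, Theorem 1 and Corollary 3 amount to the theorem of Corrêa and Suwa. Our proofs of Theorems 1 and 2 and of Corollary 3 use neither result. To my knowledge, the following are new:

* Theorem 1 and Corollary 3 in the whole remaining range $2\le q<k$, and the resulting Theorem 5(3);
* Theorem 2 and Corollary 4 for all $k,q\ge2$, including 2-forms on $\mathbb C^4$.

Parts (1) and (2) of Theorem 5 extend the case $q=2$, $r=1$ of [CLN] and follow the same scheme of proof.

### Method

Near the diagonal and away from $Z(\eta)$, the pairs of points lying on a common plaque form a manifold of dimension $n+k$. We show that this manifold lies in an analytic set of the same dimension defined in a full neighbourhood of $(0,0)$. This forces all holonomy groups to be finite, and it yields a leaf whose closure is analytic and contains $0$. Along that leaf, the Taylor series of local defining maps have a uniform radius of convergence, so one of them reaches the origin.

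Several ingredients are borrowed. The graph along the diagonal is used in the algebraicity criteria of Bost [Bo] and Bogomolov–McQuillan [BM]. We extend it by combining deformation to the normal cone with the Weierstrass polynomial method behind Rothstein's extension theorem (see [Si]). Passing from finite holonomy to first integrals is an idea of Mattei and Moussu [MM]. The radius of convergence argument is that of Cartan and Thullen.

## 2. Preliminaries

We use standard facts on analytic sets, branched coverings and normalization from [Ch, GR]. In particular, on a normal space holomorphic functions extend across analytic sets of codimension at least two, and a nowhere dense analytic set does not disconnect a connected open set.

**Lemma 6.** *Let $X$ be a second countable normal complex space and $A\subset X$ an analytic set of codimension at least two. Let $(g_i)$ be a family of holomorphic functions on $X\setminus A$ and $(d_i)$ a family of positive integers. Suppose that $\sup_i|g_i|^{1/d_i}$ is locally bounded on $X\setminus A$. Then the $g_i$ extend holomorphically to $X$, and $\sup_i|g_i|^{1/d_i}$ is locally bounded on $X$.*

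*Proof.* The restriction $\mathcal O(X)\to\mathcal O(X\setminus A)$ is a continuous linear bijection of Fréchet spaces. By the open mapping theorem, for each compact $K'\subset X$ there are a compact $K\subset X\setminus A$ and $c\ge1$ with $\sup_{K'}|g|\le c\sup_K|g|$ for all $g\in\mathcal O(X)$. Hence $\sup_{K'}|g_i|^{1/d_i}\le c\sup_K|g_i|^{1/d_i}$ for all $i$. ∎

**Setting for Sections 3–5.** We assume the hypotheses of Theorem 2 on a ball $B$ centred at $0$, and write $Z=Z(\eta)$. Replacing $S$ by $S\cap Z$, we may assume $S\subset Z$. We may also assume $0\in S$, since otherwise there is nothing to prove. Thus
$$0\in S\subset Z,\qquad \dim Z\le k-1,\qquad \dim S\le k-2 .$$

"Leaf" means a leaf of the regular foliation on $B\setminus Z$. A *foliation chart* is an open set $V\cong\tau\times\Pi$ in $B\setminus Z$, where $\tau\subset\mathbb C^q$ and $\Pi\subset\mathbb C^k$ are polydiscs and the plaques are the sets $\{c\}\times\Pi$. Put
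$$m=n+k=2n-q,\qquad \Gamma_V=\{(x,y)\in V\times V: x,y\text{ lie on the same plaque}\}.$$
Then $\Gamma_V$ is a connected manifold of dimension $m$. Its germ $\Gamma_x$ at $(x,x)$ does not depend on the chart.

## 3. The graph of the foliation is analytic

**Proposition 7.** *After shrinking $B$, there is an irreducible analytic set $R\subset B\times B$ of dimension $m$ that contains $\Gamma_V$ for every foliation chart $V$.*

*Proof.* **Step 1: deformation to the tangent bundle.** Let $C$ be the closure in $B\times\mathbb C^n$ of
$$\{(x,v): x\notin Z,\ i_v\eta(x)=0\}.$$
It is analytic, being the closure of a difference of analytic sets. It has pure dimension $m$ and contains $B\times\{0\}$. Our hypotheses say that
$$\dim(Z\times\mathbb C^n)\le m-1,\qquad \dim(S\times\mathbb C^n)\le m-2. \tag{1}$$

For a defining map $f$ on an open set $V\subset B\setminus S$, put
$$\Phi_f(x,v,t)=\frac{f(x+tv)-f(x)}{t},\qquad X_f=\{\Phi_f=0\}.$$
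The map $\Phi_f$ is holomorphic on $\{(x,v,t):x\in V,\ x+tv\in V\}$, and $\Phi_f(x,v,0)=df_x(v)$.

Every component of $\{df_x(v)=0\}\subset V\times\mathbb C^n$ has dimension at least $2n-q=m$. By (1), none lies in $Z\times\mathbb C^n$. Outside $Z\times\mathbb C^n$ this set coincides with $C$. Therefore
$$X_f\cap\{t=0\}=\bigl(C\cap(V\times\mathbb C^n)\bigr)\times\{0\}. \tag{2}$$
Every component of $X_f$ has dimension at least $m+1$. So (2) shows that the germ of $X_f$ at any of its points with $t=0$ has pure dimension $m+1$.

*Claim. For $p=(x,v)\in C$ with $x\notin S$, the germ $X_p$ of $X_f$ at $(p,0)$ does not depend on $f$.*

Let $g$ be another defining map near $x$. If $x\notin Z$, then $g=\phi\circ f$ near $x$ for a local biholomorphism $\phi$. So $X_f$ and $X_g$ agree near $(p,0)$ where $t\ne0$, and by (2) they also agree where $t=0$.

In general, take a neighbourhood of $(p,0)$ on which $\Phi_f$ and $\Phi_g$ are defined. Let $X'$ be an irreducible component of $X_f$ in this neighbourhood that passes through $(p,0)$. The set $X'\cap\{t=0\}$ has dimension $m$, so by (1) it contains a point $(x',v',0)$ with $x'\notin Z$. By the first case, $\Phi_g$ vanishes on $X'$ near that point, hence on all of $X'$. Exchanging $f$ and $g$ proves the claim.

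**Step 2: extension of the deformation.** Choose linear coordinates $(z,\zeta)\in\mathbb C^m\times\mathbb C^q$ on the $(x,v)$-space, and polydiscs $D\subset\mathbb C^m$, $D'\subset\mathbb C^q$ centred at $0$, such that $D\times D'\subset B\times\mathbb C^n$ and the projection
$$\pi\colon C':=C\cap(D\times D')\longrightarrow D$$
is a finite branched covering. By (1),
$$\Sigma=\pi\bigl(C'\cap(S\times\mathbb C^n)\bigr)$$
is an analytic subset of $D$ of codimension at least two.

Let $a\in D\setminus\Sigma$. For each of the finitely many $p\in\pi^{-1}(a)$, the germ $X_p$ has pure dimension $m+1$. By (2), the point $(p,0)$ is isolated in its fibre under the map $(z,t)\colon X_p\to\mathbb C^{m+1}$. Hence these germs have disjoint representatives, each an open subset of some $X_f$, whose union $X^a$ is a finite branched covering of a polydisc $D_a\times\Delta_a$ centred at $(a,0)$. Since $\pi$ is proper, we may take $D_a\subset D\setminus\Sigma$ so small that
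$$X^a\cap\{t=0\}=\pi^{-1}(D_a)\times\{0\}.$$

For $1\le i\le q$ let $P_i^a(z,t;\lambda)$ be the characteristic polynomial of $\zeta_i$ on this covering. It is monic in $\lambda$, has holomorphic coefficients, and for generic $(z,t)$ it equals
$$\prod_{\zeta\,:\,(z,\zeta,t)\in X^a}(\lambda-\zeta_i).$$
For $b\in D_a$, the germ of $P_i^a$ at $(b,0)$ is the product of the characteristic polynomials of $\zeta_i$ on the germs $X_p$, $p\in\pi^{-1}(b)$. By the Claim, it does not depend on $a$ or on any other choice.

Since $D\setminus\Sigma$ is connected, all these polynomials have the same degree $d$. Their expansions in $t$ therefore fit together into
$$P_i(z,t;\lambda)=\lambda^d+\sum_{j=1}^d\Bigl(\sum_{l\ge0}c_{ijl}(z)\,t^l\Bigr)\lambda^{d-j},\qquad c_{ijl}\in\mathcal O(D\setminus\Sigma).$$

By Cauchy's inequalities, $\sup_{i,j,l}|c_{ijl}|^{1/(l+1)}$ is locally bounded on $D\setminus\Sigma$. By Lemma 6, the $c_{ijl}$ extend to $D$ and this supremum is bounded near $0$. So the series converge on $D_1\times\Delta$, for some polydisc $D_1\subset D$ and some disc $\Delta\subset\mathbb C$, both centred at $0$. Define
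$$Y=\{(z,\zeta,t)\in D_1\times D'\times\Delta:\ P_i(z,t;\zeta_i)=0\text{ for }1\le i\le q\}.$$
This analytic set has two properties:

* (a) each slice $Y\cap\{t=t_0\}$ has dimension at most $m$, because its projection to $D_1$ has finite fibres;
* (b) $Y$ contains the germ $X_p$ for every $p\in\pi^{-1}(D_1\setminus\Sigma)$.

**Step 3: passing to a fixed $t\neq0$.** We return to the coordinates $(x,v)$. Let $x_0\notin Z$ satisfy $(x_0,0)\in D_1\times D'$. Let $f$ be a defining map on a neighbourhood $V\subset B\setminus Z$ of $x_0$. The derivative $\partial\Phi_f/\partial v=df_{x+tv}$ is surjective, so
$$X_f\cap(D_1\times D'\times\Delta)$$
is a manifold. It contains the whole disc $\{(x_0,0)\}\times\Delta$. Let $H$ be its connected component containing this disc.

By (2), $H$ contains $(p,0)$ for all $p\in C$ close to $(x_0,0)$. Some such $p$ lies outside $\pi^{-1}(\Sigma)$, since that set has dimension at most $m-2$. By (b), the equations of $Y$ vanish on a nonempty open subset of $H$. Hence $H\subset Y$.

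Fix $t_0\in\Delta\setminus\{0\}$. Shrink $B$ so that $(x,(y-x)/t_0)\in D_1\times D'$ for all $x,y\in B$, and put
$$R_1=\{(x,y)\in B\times B:\ (x,(y-x)/t_0,\,t_0)\in Y\}.$$
By (a), $\dim R_1\le m$. For each $x_0\in B\setminus Z$, we have just shown that $Y$ contains the germ of $X_f$ at $(x_0,0,t_0)$. Hence $R_1$ contains $\Gamma_{x_0}$.

Let $R$ be an irreducible component of $R_1$ containing one of these germs. Then $\dim R=m$. If $R$ contains $\Gamma_x$ for one point $x$ of a foliation chart $V$, it contains the connected manifold $\Gamma_V$. So the set of $x\in B\setminus Z$ with $\Gamma_x\subset R$ is nonempty, open and closed. It is therefore all of $B\setminus Z$, and $R$ contains every $\Gamma_V$. ∎

## 4. Finite holonomy and a separatrix

From now on $B$ and $R$ are as in Proposition 7. Let $\Theta$ be the space of holomorphic vector fields $\xi$ on $B$ with $i_\xi\eta=0$. By Cartan's Theorem A, these fields span the tangent space of the leaf at every point of $B\setminus Z$.

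**Lemma 8.** *Let $A\subset B\times B$ be an irreducible analytic set. Suppose that the fields $(0,\xi)$, $\xi\in\Theta$, are tangent to $A$ along a nonempty open subset of its smooth locus. If $(x,y)\in A$ and $y\notin Z$, then $(x,y')\in A$ for every $y'$ on the leaf through $y$. The same holds with the two factors exchanged.*

*Proof.* The smooth locus of $A$ is connected, so $(0,\xi)$ is tangent to all of it. As a derivation, $(0,\xi)$ therefore preserves the ideal sheaf of $A$, and so its local flow preserves $A$. Thus the set of points $y'$ of the leaf with $(x,y')\in A$ is open in the leaf. It is also closed. ∎

Fix a foliation chart $V_0$. Since $\dim\Gamma_{V_0}=\dim R$, there is a point $(a,b)\in\Gamma_{V_0}$ at which $R$ is smooth. Then
$$R=\Gamma_{V_0}\quad\text{near }(a,b). \tag{3}$$
So Lemma 8 applies to $R$, in both factors.

**Lemma 9.** *Every leaf has finite holonomy group.*

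*Proof.* Let $V\cong\tau\times\Pi$ be a foliation chart around a point $y$ of the leaf, and identify $\tau$ with the transversal through $y$. By Lemma 8,
$$R\cap(V\times V)\cong R_\tau\times\Pi\times\Pi,\qquad R_\tau=R\cap(\tau\times\tau).$$
Hence $R_\tau$ has pure dimension $m-2k=q$.

Let $h\colon(\tau,y)\to(\tau,y)$ be a holonomy germ. For $x\in\tau$ near $y$, the point $h(x)$ lies on the leaf through $x$, and $(x,x)\in R$. So $(x,h(x))\in R_\tau$ by Lemma 8. The graph of $h$ is an irreducible germ of dimension $q$. It is therefore one of the finitely many irreducible components of the germ of $R_\tau$ at $(y,y)$. ∎

**Lemma 10.** *There is an irreducible analytic set $L\subset B$ of dimension $k$ such that $0\in L$ and $L\setminus Z$ is smooth and is a leaf.*

*Proof.* Let $(a,b)$ be as in (3). We have $a\ne0$ because $0\in Z$. Let $\Lambda$ be the disc $\mathbb Ca\cap B$, and let $\Lambda'\subset\Lambda\cap V_0$ be a small disc around $a$. The set
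$$\Gamma'=\Gamma_{V_0}\cap(\Lambda'\times V_0)\cong\Lambda'\times\Pi$$
is a connected manifold of dimension $k+1$. Let $W$ be an irreducible component of $R\cap(\Lambda\times B)$ containing it. By (3), $W=\Gamma'$ near $(a,b)$. So $\dim W=k+1$, and Lemma 8 applies to $W$ in the second factor.

The set $W$ contains $(x,x)$ for all $x\in\Lambda'$, hence for all $x\in\Lambda$. In particular $(0,0)\in W$. A linear coordinate on $\Lambda$ does not vanish identically on $W$. Therefore
$$W_0=\{y\in B:(0,y)\in W\}$$
has pure dimension $k$ and contains $0$.

By Lemma 8, $W_0\setminus Z$ is a union of leaves. In a foliation chart it has the form $F\times\Pi$, where $F\subset\tau$ is discrete because $\dim W_0=k$. So $W_0\setminus Z$ is a manifold whose connected components are leaves.

Let $L$ be an irreducible component of $W_0$ through $0$. Since $\dim Z<k$, the set $L\setminus Z$ is nonempty and connected. It is thus a connected component of the manifold $W_0\setminus Z$. ∎

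## 5. Proof of Theorems 1 and 2

Let $L$ be as in Lemma 10 and put $L^\circ=L\setminus Z$. Let $\nu\colon\widetilde L\to L$ be the normalization, and fix $o\in\nu^{-1}(0)$. The set $\widetilde S=\nu^{-1}(S)$ has codimension at least two in $\widetilde L$.

We identify $\nu^{-1}(L^\circ)$ with $L^\circ$. For an open set $O\subset\widetilde L$ we write $O^\circ=O\cap L^\circ$. This set is dense in $O$, and it is connected whenever $O$ is.

**Step 1: a finitely valued defining map along $L$.** For $y\in L^\circ$ let $\mathcal D_y$ be the set of germs $(\mathbb C^n,y)\to(\mathbb C^q,0)$ of defining maps. If $g$ is one of them, every element of $\mathcal D_y$ is $\phi\circ g$ for a unique $\phi\in\operatorname{Diff}(\mathbb C^q,0)$. Under analytic continuation along the leaf, the $\mathcal D_y$ form a covering space $\mathcal D\to L^\circ$ whose monodromy is given by the holonomy of $L^\circ$.

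Fix a connected component $\mathcal E$ of $\mathcal D$. By Lemma 9, it has a finite number $N$ of sheets. It has the following local description, which is also valid at points over $Z\setminus S$.

> $(*)$ Let $p\in\widetilde L\setminus\widetilde S$. There are an arbitrarily small ball $V$ around $\nu(p)$, a neighbourhood $O$ of $p$ with $\nu(O)\subset V$, and defining maps $g^1,\dots,g^N$ on $V$ whose germs at $y$ are the $N$ elements of $\mathcal E_y$, for every $y\in O^\circ$.

To prove this, take a defining map $g$ near $\nu(p)$ with $g(\nu(p))=0$. It exists because $\nu(p)\notin S$. Let $O_1$ be a connected neighbourhood of $p$ whose image lies in the domain of $g$. Then $O_1^\circ$ is a connected open subset of a leaf, so $g$ is constant on it. By continuity the constant is $0$.

Consequently the sections $y\mapsto(\phi\circ g)_y$, for $\phi\in\operatorname{Diff}(\mathbb C^q,0)$, trivialize $\mathcal D$ over $O_1^\circ$. Over this connected set, $\mathcal E$ consists of $N$ of these sections, given by $\phi_1,\dots,\phi_N$. The maps $g^i=\phi_i\circ g$ are defining maps on every sufficiently small ball $V$ around $\nu(p)$. Taking $O=O_1\cap\nu^{-1}(V)$ proves $(*)$.

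**Step 2: a uniform radius of convergence.** Let $1\le j\le q$ and $1\le l\le N$, and let $\alpha\in\mathbb N^n$ with $|\alpha|\ge1$. For $y\in L^\circ$, let $\sigma_{j\alpha l}(y)$ be the $l$-th elementary symmetric function of the $N$ numbers
$$\frac{\partial^\alpha f_j(y)}{\alpha!},\qquad f\in\mathcal E_y,$$
where derivatives are taken in the linear coordinates of $\mathbb C^n$.

By $(*)$, the functions $\sigma_{j\alpha l}$ extend holomorphically to $\widetilde L\setminus\widetilde S$. By Cauchy's inequalities for the maps $g^i$, the function
$$\sup_{j,\alpha,l}|\sigma_{j\alpha l}|^{1/(l|\alpha|)}$$
is locally bounded there. By Lemma 6, it is bounded by some $M>0$ on a neighbourhood $O_0$ of $o$.

Every root of a polynomial $\lambda^N+a_1\lambda^{N-1}+\dots+a_N$ has modulus at most $2\max_l|a_l|^{1/l}$. Hence
$$\Bigl|\frac{\partial^\alpha f_j(y)}{\alpha!}\Bigr|\le2M^{|\alpha|}\qquad\text{for all }y\in O_0^\circ,\ f\in\mathcal E_y. \tag{4}$$

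Let $Q\subset B$ be a polydisc centred at $0$ of radius less than $1/(2M)$. Shrink $O_0$ so that it is connected and $\nu(O_0)\subset Q$. Choose $y_0\in O_0^\circ$ and an element of $\mathcal E_{y_0}$. By (4), its Taylor series converges on the polydisc of radius $1/M$ around $y_0$, which contains $Q$. We obtain a holomorphic map
$$f\colon Q\to\mathbb C^q$$
whose germ at $y_0$ belongs to $\mathcal E_{y_0}$.

**Step 3: $f$ is a defining map at $0$.** The forms $df_1\wedge\dots\wedge df_q$ and $\eta$ are pointwise linearly dependent near $y_0$, hence on all of $Q$. So
$$df_1\wedge\dots\wedge df_q=h\,\eta$$
with $h$ holomorphic on $Q\setminus Z$. Since $\operatorname{codim}Z\ge2$, the function $h$ extends to $Q$. It remains to show that $h(0)\ne0$.

Let $p\in O_0\setminus\widetilde S$, and take $V\subset Q$ and $O\subset O_0$ as in $(*)$. If the germ of $f$ at one point $y\in O^\circ$ lies in $\mathcal E_y$, then $f=g^i$ on $V$ for some $i$, by the identity principle.

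This has two consequences. First, the set of $y\in O_0^\circ$ at which the germ of $f$ lies in $\mathcal E_y$ is open and closed. It contains $y_0$, so it is all of $O_0^\circ$. Second, it now follows that $f$ is a defining map near $\nu(p)$ for every $p\in O_0\setminus\widetilde S$.

Thus $h\circ\nu$ has no zeros on $O_0\setminus\widetilde S$. As $\widetilde S$ has codimension at least two, $1/(h\circ\nu)$ extends holomorphically to $O_0$. Therefore $h(0)=h(\nu(o))\ne0$. This proves Theorem 2, and hence Theorem 1. ∎

## 6. The corollaries and sharpness

**Example A.** On $\mathbb C^n$ consider
$$\eta=\sum_{i=1}^{q+1}(-1)^{i-1}x_i\,dx_1\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_{q+1}.$$
It defines the pull-back of the radial foliation of $\mathbb C^{q+1}$, so it is integrable. Its zero set $\{x_1=\dots=x_{q+1}=0\}$ has codimension $q+1$ and dimension $k-1$. Every holomorphic first integral near $0$ is annihilated by $\sum_{i=1}^nx_i\,\partial/\partial x_i$, and so is constant. Hence $q+2$ cannot be replaced by $q+1$ in Theorems 1 and 2.

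**Example B.** The integrable form
$$dx_1\wedge\dots\wedge dx_{q-1}\wedge d(x_q^2+\dots+x_n^2)$$
has zero set $\{x_q=\dots=x_n=0\}$, of dimension $q-1$. For $k>q$ it satisfies the hypothesis of Theorem 1 and has a nonempty zero set.

*Proof of Corollary 3.* Let $Z_0$ be an irreducible component of the singular set, and let $x\in Z_0$ lie on no other component. If $\dim Z_0\ge k-1$, there is nothing to prove.

Otherwise Theorem 1 applies at $x$. Near $x$, the set $Z_0$ is then the zero set of the maximal minors of the $q\times n$ Jacobian matrix of a defining map. Each component of such a set has codimension at most $n-q+1$ [EN]. So $\dim Z_0\ge q-1$.

Examples A and B show that the bound is attained. ∎

*Proof of Corollary 4.* Write $Z=Z(\eta)$ and consider the coherent sheaf $\mathcal N=\{\omega\in\Omega^1:\omega\wedge\eta=0\}$. We first check that $\eta$ is decomposable at $x$ if and only if $\mathcal N_x$ is free.

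If $\eta=\omega_1\wedge\dots\wedge\omega_q$ near $x$, every section of $\mathcal N$ is a unique combination of the $\omega_i$ outside $Z$, and the coefficients extend across $Z$. Conversely, if $\omega_1,\dots,\omega_q$ is a local basis of $\mathcal N$, then $\omega_1\wedge\dots\wedge\omega_q=h\eta$, with $h$ holomorphic and nowhere zero outside $Z$. Since $\operatorname{codim}Z\geq2$, the function $h$ extends to a unit.

So the set $Z'\subset Z$ of points where $\eta$ is not decomposable is analytic. As $\operatorname{codim}Z\ge q+1\ge3$, Malgrange's theorem shows that $Z'$ is also the set of points where $\eta$ has no defining map.

Suppose that $Z'$ had a component of codimension at least $q+2$. At a point lying on that component only, Theorem 2 with $S=Z'$ would give a defining map, a contradiction. So all components of $Z'$ have codimension $q+1$, and they are therefore components of $Z$. ∎

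## 7. Proof of Theorem 5

We use two further classical results.

* Scheja's theorem [Sch]: if $B$ is a ball and $Z\subset B$ is analytic of codimension at least three, then $H^1(B\setminus Z,\mathcal O)=0$.
* Artin's theorem [Ar]: a system of analytic equations that has a formal power series solution has a convergent one.

**(1)** Choose a small ball $B$ around $0$ and put $U=B\setminus Z(\eta_0)$. Let $E=(\mathbb C^n)^*$, let $w\colon E^q\to\bigwedge^qE$ be the wedge product, and let $G\subset\bigwedge^qE$ be the manifold of nonzero decomposable covectors.

On linearly independent $q$-tuples, $w$ is a principal $SL_q$-bundle over $G$. Its differential along $\alpha=(\alpha_1,\dots,\alpha_q)$ gives an exact sequence of vector bundles on $U$:
$$0\to\mathfrak{sl}_q\otimes\mathcal O_U\to E^q\otimes\mathcal O_U\xrightarrow{\,dw_\alpha\,}\eta_0^*TG\to0 .$$
By Scheja's theorem, every section of $\eta_0^*TG$ over $U$ equals $dw_\alpha(\delta)$ for some $\delta\in\Omega^1(U)^q=\Omega^1(B)^q$.

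Suppose that for some $l\ge1$ we have $\beta\in\Omega^1(B)^q[s]$ with $\beta|_{s=0}=\alpha$ and
$$\eta_s-w(\beta)=\sum_{|\gamma|=l}s^\gamma\mu_\gamma+O(|s|^{l+1}).$$
For $l=1$ we can take $\beta=\alpha$.

Fix $x\in U$. For small $s$, both $\eta_s(x)$ and $w(\beta)(x)$ lie in $G$. Substituting them into local equations of $G$ and comparing terms of order $l$ gives $\mu_\gamma(x)\in T_{\eta_0(x)}G$. Hence $\mu_\gamma=dw_\alpha(\delta_\gamma)$ with $\delta_\gamma\in\Omega^1(B)^q$. Replacing $\beta$ by $\beta+\sum_{|\gamma|=l} s^\gamma\delta_\gamma$ makes the error $O(|s|^{l+1})$.

By induction, the equation
$$\eta_s=w\Bigl(\alpha+\sum_{j=1}^rs_j\theta_j\Bigr)$$
has a solution in which the $\theta_j$ are $q$-tuples of 1-forms in $dx_1,\dots,dx_n$ with coefficients in $\mathbb C[[x,s]]$. By Artin's theorem it has a convergent solution. This proves (1).

**(2)** Regard the families $\beta_i$ from (1) as 1-forms on $(\mathbb C^{n+r},0)$, and put
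$$\widehat\eta=\beta_1\wedge\dots\wedge\beta_q\wedge ds_1\wedge\dots\wedge ds_r .$$
This form is integrable because each $\eta_s$ is. Its zero set meets $\{s=0\}$ in $Z(\eta_0)$, so it has codimension at least three at the origin. By Malgrange's theorem, the module generated by the $\beta_i$ and the $ds_j$ has a basis $dF_1,\dots,dF_{q+r}$.

The matrix expressing $ds_1,\dots,ds_r$ in this basis has rank $r$ at the origin, since the $ds_j$ are linearly independent there. So, after renumbering, $dF_1,\dots,dF_q,ds_1,\dots,ds_r$ is also a basis. Thus
$$\widehat\eta=u\,dF_1\wedge\dots\wedge dF_q\wedge ds_1\wedge\dots\wedge ds_r$$
with $u$ a unit. This gives (2), with $f_{i,s}=F_i(\cdot,s)$ and $u_s=u(\cdot,s)$.

**(3)** By Theorem 1, $\eta_0$ is decomposable. Since $q+2\ge3$, parts (1) and (2) apply. ∎
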